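# A connectivity theorem for families of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an analogue of Nori's connectivity theorem for families of curves of genus $g$. It applies to every cover of the moduli space and, generically, to every subvariety, in a range of degrees governed by $g$ minus the codimension. We deduce that $H^i(\Gamma,V_\lambda)=0$ for every finite index subgroup $\Gamma$ of the mapping class group whenever $3i<|\lambda|\le g-i$. We also find the largest dimension of a family of curves on which the $s$-th Beauville component of the curve in its Jacobian is algebraically trivial. For $1\le s<g/2$ it is $2g+2s-3$, the dimension of the $(s+1)$-gonal locus.

## 1. Introduction

How much of a graph can be recovered from its Jacobian depends on how well connected the graph is. This is the content of the Torelli theorem of L. Caporaso and F. Viviani [CV], whose proof rests on the linear forms that the edges define on the space of cycles. A connected graph is $k$-edge connected exactly when any $k-1$ of these forms are independent. On an algebraic curve the same role is played by the evaluation of holomorphic differentials at points, and the resulting measure of connectivity is the gonality. In this paper we stay on the side of curves. We show that this independence property controls the cohomology of the powers of a curve, and the cycles on its Jacobian, in every sufficiently large family.

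The model is M. Nori's connectivity theorem [Nor] for complete intersections. It describes the low degree cohomology of the universal family after *any* smooth base change, and this is what makes it applicable to algebraic cycles. For curves of large genus, the cohomology of the fibre powers of the universal curve was computed by E. Looijenga [Loo]. His computation depends on Harer stability, which says nothing about a general cover or subvariety of $\mathcal M_g$.

**Problem 1.** *Which part of Looijenga's description remains true over an arbitrary cover of $\mathcal M_g$, or over a subvariety?*

Our answer is Theorem 3.1.1. Consider the space of $n$ distinct points in the fibres of a family, and take its cohomology relative to the maps forgetting points. If the base is smooth over $\mathcal M_g$, this cohomology vanishes in all degrees $j<2n$ with $j\le g$. On a dense open subset of any subvariety of codimension $c$, the same holds with $g$ replaced by the largest odd integer not exceeding $g-c$.

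In Theorem 4.1.1 we translate this into a statement on symplectic local systems. For every finite index subgroup $\Gamma$ of the mapping class group and $i+|\lambda|\le g$, the group $H^i(\Gamma,V_\lambda)$ vanishes if $3i<|\lambda|$, and it is independent of $\Gamma$ if $3i=|\lambda|$. Such results were known for the full group [Loo], for $i=1$ when $\Gamma$ contains the Torelli group [Hai], and for level subgroups in a quadratic range [Put].

We next turn to cycles. Modulo algebraic equivalence, a curve in its Jacobian decomposes as $[C]=\sum_s C_{(s)}$, where multiplication by $n$ pushes $C_{(s)}$ forward to $n^{s+2}C_{(s)}$. E. Colombo and B. van Geemen [CvG] proved that $C_{(s)}=0$ if $C$ has gonality at most $s+1$.

**Problem 2.** *How many moduli can a family of curves have, if $C_{(s)}=0$ on all of its members?*

For $s=1$ this concerns the Ceresa cycle [Cer], and it was studied in [CP] and [PZ]; see [Zha] and [SS] for methods using graphs. For $s\ge2$, N. Fakhruddin [Fak] and C. Voisin [Voi2] showed that $C_{(s)}\ne0$ for a very general curve when, respectively, $s=2$ and $g\ge 11$, or $g>s(s+3)/2$. Voisin conjectured that $g\geq 2s+1$ suffices [Voi2, Conj. 0.4]. Corollary 5.1.2 solves Problem 2 for all $g$ and $s$: no such family is larger than the $(s+1)$-gonal locus. In particular the conjectured nonvanishing holds not only on $\mathcal M_g$, but at the very general point of every subvariety of codimension less than $g-2s$.

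The key step is Lemma 3.2.1. Logarithmic forms along the diagonals are quadratic differentials with poles at the marked points. Exchanging the marked points with the variables of these differentials turns their cohomology into a question about special divisors.

Several ideas are borrowed. Pushing a line bundle forward in two ways is familiar from the theory of syzygies [Voi1], [EL]. Multiplication into quadratic differentials is used to study arbitrary covers of moduli spaces in [LL]. The induction in Section 3.3 is in the spirit of [Gre], and the use of Hodge symmetry in Section 3.4 is Nori's. Section 4.2 combines the stratification used in [Loo] with derived quotients of the kind used in [GKR].

## 2. Preliminaries

### 2.1. Families and reduced cohomology

Varieties are complex and quasi-projective, and $g\ge2$. Cohomology has complex coefficients unless otherwise indicated. We write $A^*(X)$ for the rational Chow ring modulo algebraic equivalence, and $[n]=\{1,\dots,n\}$. The empty set has infinite codimension.

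A *family* is a smooth projective morphism $\pi:\mathcal C\to B$, with connected fibres of genus $g$, onto a smooth connected variety. Its *number of moduli* is the dimension of the image of $B$ in $\mathcal M_g$. We write this number as $3g-3-c$.

For a finite set $I$, let $\pi_I:\mathcal C^I\to B$ be the fibre power, and let $\mathcal F_I\subset\mathcal C^I$ be the complement of the diagonals. In particular $\mathcal F_\emptyset=B$.

Suppose we are given complexes $K_I$ for $I\subset[n]$, with compatible maps $K_I\to K_{I'}$ for $I\subset I'$. We denote by $\operatorname{Tot}_IK_I$ the total complex in which $K_I$ is placed in position $|I|-n$. Derived direct images are computed with Godement resolutions, so that such total complexes make sense.

**Definition 2.1.1.** Let $\mathbb E$ be a local system, or a bounded complex of sheaves, on $B$. The *reduced cohomology* is
$$\tilde H^j_n(B,\mathbb E)=H^j\bigl(\operatorname{Tot}_{I\subset[n]}R\Gamma(\mathcal F_I,\mathbb E)\bigr),$$
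the maps being the pull-backs. We omit $\mathbb E$ when it is $\mathbb C$.

**Remark 2.1.2.** In Harer's stable range, $H^*(\mathcal M_{g,n})=H^*(\mathcal M_g)[\psi_1,\dots,\psi_n]$ by [Loo]. There the reduced cohomology is the ideal generated by $\psi_1\cdots\psi_n$, which begins in degree $2n$.

### 2.2. Logarithmic forms along the diagonals

Let $x_I=\sum_{i\in I}x_i$ be the universal divisor on $\mathcal C\times_B\mathcal C^I$, and let $\mathrm{pr}$ be the projection to $\mathcal C^I$. For a line bundle $L$ on $\mathcal C$ of relative degree greater than $2g-2$, set
$$V_I(L)=\mathrm{pr}_*L(x_I).$$
This is a vector bundle, containing $\pi_I^*\pi_*L$ as a subbundle.

Let $\omega$ be the relative canonical bundle, and let $\mathrm{ks}:\pi_*\omega^2\to\Omega^1_B$ be the dual of the Kodaira–Spencer map. We define the vector bundle $E_I$ as the push-out
$$E_I=\bigl(V_I(\omega^2)\oplus\pi_I^*\Omega^1_B\bigr)/\pi_I^*\pi_*\omega^2 .$$
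By the deformation theory of pointed curves, $E_I$ restricts to the cotangent bundle on $\mathcal F_I$. The pull-back of forms under a forgetful map corresponds to the inclusion $\omega^2(x_I)\subset\omega^2(x_{I'})$.

Let $X_I$ be the space of stable $I$-pointed curves consisting of a fibre of $\pi$ with rational tails, that is, the relative Fulton–MacPherson space [FM]. It is smooth, and $X_I\smallsetminus\mathcal F_I$ is a normal crossings divisor. The map $\rho:X_I\to\mathcal C^I$ is projective and birational, and the forgetful maps extend to the $X_I$.

**Lemma 2.2.1.** *As sheaves of rational forms on $X_I$, we have $\Omega^\bullet_{X_I}(\log)\subset\rho^*\Lambda^\bullet E_I$, and the right-hand side is closed under $d$.*

*Proof.* Let $\mathcal C'\to X_I$ be the universal stable curve, with sections $\sigma_i$ and dualizing sheaf $\omega'$. The logarithmic cotangent bundle of $\overline{\mathcal M}_{g,I}$ is the direct image of $\omega'^2(\sum\sigma_i)$. Hence $\Omega^1_{X_I}(\log)$ is obtained from this direct image by the same push-out that defines $E_I$.

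The contraction $\mathcal C'\to\mathcal C\times_BX_I$ is an isomorphism outside a subset of codimension two in the target. So a section of $\omega'^2(\sum\sigma_i)$ defines a section of $\omega^2(x_I)$. This proves the inclusion.

Let $U\subset\mathcal C^I$ be the set of points lying on at most one diagonal. Over $U$, the map $\rho$ is an isomorphism, and the contraction is the blow-up of the locus where two sections meet. If $R$ is its exceptional divisor, then $\omega$ pulls back to $\omega'(-R)$ and $x_I$ pulls back to $\sum\sigma_i+2R$. Thus the inclusion is an equality over $U$.

The complement of $U$ has codimension at least two. Therefore the sections of $\Lambda^pE_I$ are the rational forms that are logarithmic on $U$, and this condition is preserved by $d$. Finally, for a local function $h$ on $X_I$ we have $d(h\,\rho^*\alpha)=dh\wedge\rho^*\alpha+h\,\rho^*d\alpha$, and $dh\in\rho^*E_I$. ∎

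**Definition 2.2.2.** Let $r\le g$. A family *satisfies* $(D_r)$ if, for all $n,p\ge0$,
$$\mathcal H^q\bigl(\operatorname{Tot}_{I\subset[n]}R\pi_{I*}\Lambda^pE_I\bigr)=0\qquad\text{whenever } q<n\ \text{ and }\ p+q\le r .$$
Here $q$ may be negative.

**Remark 2.2.3.** Condition $(D_r)$ is preserved by a smooth base change $B'\to B$. Indeed, the new bundle $E_I$ is an extension of $\Omega^1_{B'/B}$ by the pull-back of the old one, compatibly with the forgetful maps.

### 2.3. Special divisors

For a curve $C$, let $\kappa_e=\kappa_e(C)$ be the codimension in $C^e$ of the locus where $h^0(y_1+\dots+y_e)\ge2$.

**Lemma 2.3.1.** *Let $\mathcal C\to B$ be a family with $3g-3-c$ moduli.*

(i) *If $B\to\mathcal M_g$ is smooth, the locus where $h^0(y_1+\dots+y_e)\ge2$ has codimension at least $g-e+1$ in $\mathcal C^e$.*

(ii) *In general there is a dense open subset $B_0\subset B$ over which $\mathrm{ks}$ has constant rank, with kernel of rank $c$, and over which every fibre satisfies*
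$$\kappa_e\le g-e\ \Longrightarrow\ 2\kappa_e\ge g-c .$$

*Proof.* A divisor as in (i) is the sum of a fibre of a map $C\to\mathbb P^1$ of some degree $e'\le e$ and of $e-e'$ further points. Such maps depend on at most $2g+2e'-5$ parameters, up to isomorphism. Over $\mathcal M_g$ the locus therefore has dimension at most $2g+2e-4$, inside a space of dimension $3g-3+e$. This proves (i).

For (ii), consider the reduced relative scheme of complete base point free pencils of degree at most $g$. By generic smoothness we may shrink $B$ so that this scheme is a finite union of locally closed subvarieties smooth over $B$, and so that $\mathrm{ks}$ has constant rank.

Fix a fibre $C$, and let $N\subset H^0(2K_C)$ be the kernel of $\mathrm{ks}$. Every such pencil $f:C\to\mathbb P^1$ now deforms to first order along every tangent vector to $B$. Hence every Kodaira–Spencer class maps to zero in $H^1(f^*T_{\mathbb P^1})$. Dually, with $M=f^*\mathcal O(1)$,
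$$df\cdot H^0(K_C-2M)\subset N. \tag{2.1}$$

Suppose $\kappa=\kappa_e\le g-e$, and take a component of codimension $\kappa$ of the locus of special divisors. Its general member has $h^0=2$, by [ACGH, Lemma IV.1.7]. Removing base points, we obtain an irreducible family of complete base point free pencils $M$, of some degree $e'\le e$ and of dimension $\delta\ge e'-1-\kappa$.

Let $h=h^0(K_C-2M)$ for a general $M$ in this family. By the base point free pencil trick, the tangent space to $W^1_{e'}(C)$ at $M$ has dimension $2e'-g-2+h$; see [ACGH, Prop. IV.4.2]. This dimension is at least $\delta$, so
$$h\ge g+1-e'-\kappa\ge1 .$$

The pairs $(M,[\eta])$ with $0\neq\eta\in H^0(K_C-2M)$ thus form a variety of dimension $\delta+h-1$. By (2.1), the assignment $(M,[\eta])\mapsto[df\cdot\eta]$ maps it to $\mathbb P(N)$. This map has finite fibres: the divisor of $df\cdot\eta$ leaves finitely many choices for the divisor of $df$, whose class $K_C+2M$ leaves finitely many choices for $M$. We conclude that $c\ge\delta+h\ge g-2\kappa$. ∎

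## 3. Connectivity theorem for families of curves

### 3.1. Statement of the theorem

**Theorem 3.1.1.** *Let $\mathcal C\to B$ be a family with $3g-3-c$ moduli. Assume one of the following.*

(i) *The map $B\to\mathcal M_g$ is smooth, and $r=g$.*

(ii) *The integer $r$ is odd, $1\le r\le g-c$, and $B$ has been replaced by the dense open subset $B_0$ of Lemma 2.3.1.*

*Then the family satisfies $(D_r)$, and for every smooth morphism $B'\to B$ we have*
$$\tilde H^j_n(B')=0\qquad\text{for } j<2n,\ \ j\le r .$$

By Remark 2.1.2, the bound $j<2n$ cannot be improved. We shall see in Section 5 that $(D_r)$ can fail for $r=g-c+1$.

### 3.2. Exchanging the variables

Let $L$ be a line bundle on $\mathcal C$ of relative degree greater than $2g-2$. Let $N\subset\pi_*L$ be a subbundle, and let $A$ be a relative effective divisor. We set
$$\mathsf K^p_n(L,N,A)=\operatorname{Tot}_{I\subset[n]}R\pi_{I*}\Bigl(\Lambda^p\bigl(V_I(L)/N\bigr)\otimes\mathcal O(A)^{\boxtimes I}\Bigr).$$
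The maps are induced by the inclusions $L(x_I)\subset L(x_{I'})$ and $\mathcal O\subset\mathcal O(A)$.

**Lemma 3.2.1.** *Let $Y\subset\mathcal C^p$ be the locus where $h^0(A+y_1+\dots+y_p)\ge2$. Then $\mathcal H^q\mathsf K^p_n(L,0,A)=0$ for $q<\min(n,\operatorname{codim}Y)$.*

*Proof.* An exterior power is a natural direct summand of a tensor power, so we may replace $\Lambda^pV_I(L)$ by $V_I(L)^{\otimes p}$. On $\mathcal C^p\times_B\mathcal C^I$, with coordinates $y_k$ and $x_i$, consider the line bundle
$$\Bigl(L^{\boxtimes p}\boxtimes\mathcal O(A)^{\boxtimes I}\Bigr)\Bigl(\sum_{k,i}\{y_k=x_i\}\Bigr).$$
We apply the Künneth formula in two ways. The derived direct image of this bundle on $\mathcal C^I$ is $V_I(L)^{\otimes p}\otimes\mathcal O(A)^{\boxtimes I}$. Its derived direct image on $\mathcal C^p$ is $L^{\boxtimes p}\otimes\mathbb G^{\otimes I}$, where $\mathbb G$ is the perfect complex with fibres $R\Gamma(C,\mathcal O(A+\sum y_k))$.

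In the second description the maps of the cube insert the canonical section $\mathcal O\to\mathbb G$. Let $\mathbb L$ be the cone of this section. Our total complex is then the derived direct image on $B$ of $L^{\boxtimes p}\otimes\mathbb L^{\otimes n}$. It suffices to prove that $\mathbb L^{\otimes n}$ has no cohomology sheaves in the stated range.

Locally $\mathbb G$ is a complex of vector bundles $G^0\to G^1$, and the canonical section of $G^0$ vanishes nowhere. So $\mathbb L$ is the complex of vector bundles $G^0/\mathcal O\to G^1$, whose differential is injective on fibres outside $Y$. Consequently $\mathbb L^{\otimes n}$ is locally a complex of vector bundles in degrees $0,\dots,n$, which outside $Y$ is exact in degrees less than $n$.

Put $t=\min(n,\operatorname{codim}Y)$. Suppose that some cohomology sheaf of degree less than $t$ is nonzero, and localize at a generic point of the union of their supports. The local ring has depth at least $t$, and these cohomology modules have finite length. The acyclicity lemma [PSz, I.1.8], applied to the terms of degrees $0,\dots,t$, shows that they vanish. This is a contradiction. ∎

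### 3.3. Families with fewer moduli

We now allow $N\ne0$, and work with a single curve $C$. Assume that $r$ is an integer such that, for all $e$,
$$\kappa_e\le g-e\ \Longrightarrow\ \kappa_e>r/2 . \tag{3.1}$$

Call an effective divisor $A$ *generic* if, for every $p$, the locus where $h^0(A+y_1+\dots+y_p)\ge2$ has codimension at least $\kappa_{\deg A+p}$ in $C^p$. The zero divisor is generic. If $A$ is generic, so is $A+z$ for a general point $z$, by the theorem on the dimension of fibres.

**Proposition 3.3.1.** *Assume (3.1). Let $A$ be generic, and let $N\subset H^0(L)$ satisfy $\deg L-\dim N>2g-2$. Then $H^q\mathsf K^p_n(L,N,A)=0$ whenever*
$$q<n,\qquad p+q\le r,\qquad p+q+\deg A+\dim N\le g .$$

*Proof.* Suppose first that $N=0$. Put $e=\deg A+p$, so that $q\le g-e$. If $\kappa_e>q$, Lemma 3.2.1 applies. Otherwise (3.1) gives $q\ge\kappa_e>r/2$, and hence $p<r/2<\kappa_e$. Then $Y$ is empty, and Lemma 3.2.1 applies again.

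For $N\ne0$ we use induction on $n+\dim N$. Choose a point $z$ such that $A+z$ is generic and some $\nu\in N$ does not vanish at $z$. Write $N=N'\oplus\mathbb C\nu$, where $N'\subset H^0(L-z)$. On $C^I$ let $T=\sum_{i\in I}\{x_i=z\}$, and set
$$W=V_I(L)/N',\qquad \mathcal E=W/\nu=V_I(L)/N,\qquad \mathcal E'=V_I(L-z)/N'.$$
Evaluation at $z$ is a surjection $W\to\mathcal O(T)$ with kernel $\mathcal E'$. It sends $\nu$ to an equation $\tau$ of $T$. In particular $\nu|_T$ is a nowhere vanishing section of $\mathcal E'|_T$.

Taking the wedge product with $\nu$, and then contracting with the evaluation, gives a map $\Lambda^p\mathcal E\to\Lambda^p\mathcal E'(T)$. We claim that it fits into an exact sequence
$$0\to\Lambda^p\mathcal E\to\Lambda^p\mathcal E'(T)\to\Lambda^p\bigl(\mathcal E'|_T/\nu\bigr)(T)\to0 . \tag{3.2}$$
Away from $T$ the map is an isomorphism. Near a point of $T$, write $\nu=\tau w+u$, where $w$ has value $1$ and $u\in\mathcal E'$. Extend $u$ to a basis $u,e_1,e_2,\dots$ of $\mathcal E'$. Then $w,e_1,e_2,\dots$ is a basis of $\mathcal E$. For an exterior monomial $e$ in the $e_k$, the map sends $e$ to $\tau e$ and $w\wedge e$ to $-u\wedge e$. This proves the claim.

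The last term of (3.2) is a vector bundle on the simple normal crossings divisor $T$. We replace it by its Mayer–Vietoris resolution, whose terms are its restrictions to the strata
$$T_J=\{x_i=z\text{ for all } i\in J\}\cong C^{I\smallsetminus J},\qquad \emptyset\ne J\subset I .$$
On $T_J$, the bundle $\mathcal E'/\nu$ is $V_{I\smallsetminus J}\bigl(L+(|J|-1)z\bigr)/N$. The line bundle $\mathcal O(T)$ restricts to $\mathcal O(z)^{\boxtimes (I\smallsetminus J)}$, up to a one-dimensional vector space depending only on $J$.

This resolution is compatible with enlarging $I$. Adding an index $k$ multiplies by the equation of $\{x_k=z\}$, which vanishes on the new strata. We may therefore tensor with $\mathcal O(A)^{\boxtimes I}$ and take total complexes. We find that $\mathsf K^p_n(L,N,A)$ is quasi-isomorphic to a successive extension of the complexes
$$\mathsf K^p_n(L-z,\,N',\,A+z)\qquad\text{and}\qquad \mathsf K^p_{n-|J|}\bigl(L+(|J|-1)z,\,N,\,A+z\bigr)[-|J|],$$
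for $\emptyset\ne J\subset[n]$.

In the first complex $\deg A+\dim N$ is unchanged. In the others it increases by one, while $n$ and $q$ both decrease by $|J|\ge1$. In no case does $\deg L-\dim N$ decrease. By induction none of these complexes has cohomology in degree $q$. ∎

### 3.4. Proof of Theorem 3.1.1

We first prove $(D_r)$. In both cases $\mathrm{ks}$ has constant rank; let $N$ be its kernel. Then $E_I$ is an extension of the vector bundle $\pi_I^*\operatorname{coker}(\mathrm{ks})$ by $V_I(\omega^2)/N$. So it is enough to show that $\mathcal H^q\mathsf K^p_n(\omega^2,N,0)=0$ for $q<n$ and $p+q\le r$.

In case (i) we have $N=0$. Lemma 2.3.1(i) gives $\operatorname{codim}Y\ge g-p+1>q$, and we conclude by Lemma 3.2.1.

In case (ii), every fibre satisfies (3.1), by Lemma 2.3.1(ii) and because $r$ is odd. Also $c\le g-1$, so that $\deg\omega^2-c>2g-2$. Proposition 3.3.1 gives the vanishing on every fibre. The complex is perfect and its formation commutes with base change, so its cohomology sheaves vanish as well.

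By Remark 2.2.3, the rest of the theorem is part (i) of the next proposition. Part (ii) is needed in Section 5.

**Proposition 3.4.1.** *Suppose that $\mathcal C\to B$ satisfies $(D_r)$, and let $j\le r$.*

(i) *If $j<2n$, then $\tilde H^j_n(B)=0$.*

(ii) *Let $f:\mathcal D\to B$ be a smooth projective morphism whose fibres are connected curves, and let $\mathbb V=R^1f_*\mathbb C$. If $j<2n-1$, then $\tilde H^j_n(B,\mathbb V)=0$.*

*Proof.* (i) By induction on $|I|$, choose smooth projective compactifications $\overline X_I$ of $X_I$ such that $\overline X_I\smallsetminus\mathcal F_I$ has normal crossings and the forgetful maps extend. The logarithmic de Rham complexes of the $\overline X_I$ define a mixed Hodge structure on $\tilde H^j_n(B)$; see [Del] and [PS, Ch. 3–5].

This structure is a successive extension of subquotients of the groups $H^{j+n-|I|}(\mathcal F_I)$. As the $\mathcal F_I$ are smooth, its weights are at least $j$. By Hodge symmetry, it is therefore enough to show that $F^a\tilde H^j_n(B)=0$ for $a=\lceil j/2\rceil$.

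Now $F^a$ is the image in algebraic de Rham cohomology of
$$H^j\operatorname{Tot}_IR\Gamma\bigl(\overline X_I,\Omega^{\ge a}(\log)\bigr).$$
By Lemma 2.2.1, this map factors through
$$H^j\operatorname{Tot}_IR\Gamma\bigl(X_I,\rho^*\Lambda^{\ge a}E_I\bigr).$$
Since $R\rho_*\mathcal O=\mathcal O$, the last group is a successive extension of subquotients of
$$H^q\bigl(B,\operatorname{Tot}_IR\pi_{I*}\Lambda^pE_I\bigr),\qquad p+q=j,\quad p\ge a .$$
Here $q\le j/2<n$ and $p+q\le r$. These groups vanish by $(D_r)$, applied to all degrees $q'\le q$.

(ii) We repeat the argument for the cube of dimension $n+1$ formed by the varieties $\mathcal F_I$ and $\mathcal F_I\times_B\mathcal D$. Its total cohomology is $\tilde H^*_n(B,\mathbb K)$, where $\mathbb K$ is the cone of $\mathbb C\to Rf_*\mathbb C$.

Let $E^{\mathcal D}_I$ be the bundle of Section 2.2 for the family pulled back to $\mathcal D$. The cone of $\Lambda^pE_I\to Rf_*\Lambda^pE_I^{\mathcal D}$ is a successive extension, natural in $I$, of the complexes
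$$\Lambda^{p-u}E_I\otimes R^vf_*\Omega^u_{\mathcal D/B}[-v],\qquad (u,v)=(0,1),\ (1,0),\ (1,1).$$
Since $u+v\ge1$, condition $(D_r)$ gives the required vanishing for $q<n$ and $p+q\le r+1$. Hence $\tilde H^k_n(B,\mathbb K)=0$ for $k<2n$ and $k\le r+1$.

The triangle $\mathbb V[-1]\to\mathbb K\to\mathbb C[-2]$ gives an exact sequence
$$\tilde H^{j-2}_n(B)\to\tilde H^j_n(B,\mathbb V)\to\tilde H^{j+1}_n(B,\mathbb K).$$
Both outer terms vanish, and (ii) follows. ∎

## 4. Cohomology with symplectic coefficients

### 4.1. Statement of the theorem

Let $\mathbb H=R^1\pi_*\mathbb C$. Denote by $\mathbb H^{[m]}\subset\mathbb H^{\otimes m}$ the local system of traceless tensors, that is, those killed by all contractions with the intersection form. For $m\le g$ it is a direct sum of the symplectic local systems $V_\lambda$ with $|\lambda|=m$, and all of them occur [FH, §17.3].

**Theorem 4.1.1.** *Suppose that $\mathcal C\to B$ satisfies $(D_r)$, and let $i+m\le r$.*

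(i) *If $3i<m$, then $H^i(B,\mathbb H^{[m]})=0$.*

(ii) *If $3i=m$, then $H^i(B,\mathbb H^{[m]})$ has a natural basis indexed by the partitions of $[m]$ into triples.*

**Corollary 4.1.2.** *Let $\Gamma$ be any finite index subgroup of the mapping class group $\mathrm{Mod}_g$, and let $i+|\lambda|\le g$. If $3i<|\lambda|$, then $H^i(\Gamma,V_\lambda)=0$. If $3i=|\lambda|$, the restriction $H^i(\mathrm{Mod}_g,V_\lambda)\to H^i(\Gamma,V_\lambda)$ is an isomorphism.*

*Proof.* Choose a finite index normal subgroup $\Gamma'$ of $\mathrm{Mod}_g$ contained in $\Gamma$ and in the level 3 subgroup. The quotient of Teichmüller space by $\Gamma'$ is an aspherical variety $B$, étale over $\mathcal M_g$. So Theorem 4.1.1 applies with $r=g$. The basis in part (ii) is fixed by $\mathrm{Mod}_g/\Gamma'$, being natural. Now take invariants under $\Gamma/\Gamma'$. ∎

### 4.2. Dividing by the diagonals

Fix a local system $\mathbb E$ on $B$. For a finite set $J$, let $\mathsf C(J)$ be the complex of currents on $\mathcal C^J$ with values in $\mathbb E$. It computes $H^*(\mathcal C^J,\mathbb E)$.

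Let $S$ be a nonempty finite set disjoint from $J$. Pulling back to $\mathcal C\times_B\mathcal C^J$, and then pushing forward along the small diagonal $\mathcal C\to\mathcal C^S$, defines a chain map
$$\delta_S:\mathsf C(J)\to\mathsf C(J\sqcup S)$$
of degree $2|S|-2$. The maps attached to disjoint sets commute.

A *packing* of $J$ is a set $\mathcal S$ of pairwise disjoint nonempty subsets of $J$, called its blocks. We write $J\smallsetminus\mathcal S$ for the complement of their union, and $\delta_{\mathcal S}$ for the product of the corresponding maps. Introduce anticommuting symbols $\epsilon_S$ of degree $2|S|-3$, and form the Koszul complex
$$\mathsf Q(J)=\bigoplus_{\mathcal S}\epsilon_{\mathcal S}\,\mathsf C(J\smallsetminus\mathcal S),\qquad d\epsilon_S=\delta_S .$$
Let $\mathsf Q_t(J)$ be the subcomplex in which all blocks have at most $t$ elements. Thus $\mathsf Q_0(J)=\mathsf C(J)$.

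**Lemma 4.2.1.** *Let $w\ge0$. Suppose that $\tilde H^j_n(B,\mathbb E)=0$ for all $n$ and all $j\le r$ with $j<2n-w$. Then $H^j\mathsf Q(J)=0$ for $j\le r$ with $j<2|J|-w$.*

*Proof.* We replace currents by semialgebraic Borel–Moore chains; see [KS, §9.2] for such chain complexes. They map quasi-isomorphically to currents, compatibly with pull-back by smooth maps and push-forward by closed embeddings. Moreover, if $Z\subset X$ is closed, the chains on $X$ modulo those on $Z$ are the chains on $X\smallsetminus Z$.

The space $\mathcal C^{J\smallsetminus\mathcal S}$ is stratified by the spaces $\mathcal F_R$, where $R$ runs over the partitions of $J\smallsetminus\mathcal S$. To the stratum $\mathcal F_R$ in the summand $\epsilon_{\mathcal S}\mathsf C(J\smallsetminus\mathcal S)$ we attach the partition $P=R\cup\mathcal S$ of $J$. The chains supported on strata with $|P|\le n$ form a subcomplex of $\mathsf Q(J)$.

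The graded pieces of this filtration are direct sums over the partitions $P$. The summand attached to $P$ is the total complex of the chains on the spaces $\mathcal F_R$, for all $R\subset P$, with the pull-back maps. Comparing chains with differential forms through currents, we see that its cohomology in degree $j$ is
$$\tilde H_n^{\,j-2(|J|-n)}(B,\mathbb E),\qquad n=|P| .$$
This vanishes in the stated range. ∎

**Lemma 4.2.2.** *The complex $\mathsf Q_t(J)$ is a quasi-isomorphic subcomplex of a finitely filtered complex $\mathsf T=\mathsf T^0\supset\mathsf T^1\supset\cdots$ with*
$$\mathsf T^k/\mathsf T^{k+1}=\bigoplus_{\mathcal X}x_{\mathcal X}\,\mathsf Q(J\smallsetminus\mathcal X).$$
*Here $\mathcal X$ runs over the packings with $k$ blocks, each having more than $t$ elements, and $x_{\mathcal X}$ is a symbol of degree $\sum_{S\in\mathcal X}(2|S|-2)$. If $\alpha\in\mathsf C(J\smallsetminus\mathcal X)$ is closed, then $x_{\mathcal X}\alpha$ is closed and cohomologous to $\delta_{\mathcal X}\alpha$.*

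*Proof.* Call a block *large* if it has more than $t$ elements. Introduce commuting symbols $x_S$ for the large blocks, and set $\mathsf T=\bigoplus_{\mathcal X}x_{\mathcal X}\mathsf Q(J\smallsetminus\mathcal X)$. We modify the differential by putting $d\epsilon_S=\delta_S-x_S$ for large $S$, and we filter by the number of symbols $x_S$. The graded pieces are as stated. The last assertion follows by applying the formula for $d\epsilon_S$ to one block at a time.

Now filter $\mathsf T/\mathsf Q_t(J)$ by the total number of large blocks, whether they carry $\epsilon$ or $x$. The graded pieces are direct sums of complexes
$$\bigotimes_{S\in\mathcal U}\bigl(\mathbb C\epsilon_S\xrightarrow{\ \sim\ }\mathbb Cx_S\bigr)\otimes\mathsf Q_t(J\smallsetminus\mathcal U),\qquad\mathcal U\ne\emptyset .$$
They are acyclic, and hence so is $\mathsf T/\mathsf Q_t(J)$. ∎

### 4.3. Proof of Theorem 4.1.1

Take $\mathbb E=\mathbb C$. We compute the cohomology of $\mathsf Q_2([m])$ in two ways.

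*First computation.* We use Lemma 4.2.2 with $t=2$. By Proposition 3.4.1(i) and Lemma 4.2.1, a summand $x_{\mathcal X}\mathsf Q(J)$ has cohomology in a degree $j\le r$ only if
$$j\ge\sum_{S\in\mathcal X}(2|S|-2)+2|J|\ge\frac{4m}{3}.$$
The second inequality is an equality exactly when $J=\emptyset$ and all blocks are triples. In that case the cohomology in degree $4m/3$ is spanned by the cocycle $x_{\mathcal X}$.

Hence, for $j\le r$, the group $H^j\mathsf Q_2([m])$ vanishes if $j<4m/3$. If $j=4m/3$, it has as a basis the products of triple diagonals.

*Second computation.* The complex $\mathsf Q_2([m])$ consists of the global sections of a complex of fine sheaves on $B$. We determine its cohomology sheaves $\mathcal H^k$.

On a fibre write $H^*(C)=\mathbb C1\oplus H\oplus\mathbb C\,o$, where $o$ is the class of a point. The map $\delta_{\{a\}}$ inserts $1$. The map $\delta_{\{a,b\}}$ inserts $\theta+1\otimes o+o\otimes1$, where $\theta\in H\otimes H$ is the invariant tensor. For $|K|\le g$ we have the classical decomposition
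$$H^{\otimes K}=\bigoplus_{\mathcal S}\theta_{\mathcal S}\otimes H^{[K\smallsetminus\mathcal S]},$$
where $\mathcal S$ runs over the packings of $K$ by pairs; see [FH, §17.3 and §25.3].

Put $P(J)=\bigoplus_{K\subset J}H^{[K]}\otimes o^{\otimes(J\smallsetminus K)}$. Filtering by the number of factors equal to $1$, we deduce that for $|J|\le g$
$$H^*(C^J)=\bigoplus_{\mathcal S}\delta_{\mathcal S}\,P(J\smallsetminus\mathcal S),$$
where the blocks of $\mathcal S$ have at most two elements and each $\delta_{\mathcal S}$ is injective.

Since $m\le g$, the Koszul complex $\bigoplus\epsilon_{\mathcal S}H^*(C^{[m]\smallsetminus\mathcal S})$, taken over these packings, is the direct sum of $P([m])$ and of acyclic cubes. Therefore $\mathcal H^k=0$ for $k<m$, and
$$\mathcal H^{m+u}\cong\bigl(\mathbb H^{[m-u]}\bigr)^{\oplus\binom mu}\qquad(u\ge0).$$

*Conclusion.* We argue by induction on $m$. Let $3i\le m$ and $i+m\le r$. If $u\ge1$ and $a\le i-u$, then $3a<m-u$, so $H^a(B,\mathcal H^{m+u})=0$ by induction. The spectral sequence $H^a(B,\mathcal H^k)\Rightarrow H^{a+k}\mathsf Q_2([m])$ thus gives
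$$H^i(B,\mathbb H^{[m]})\cong H^{i+m}\mathsf Q_2([m]).$$
As $i+m\le4m/3$, with equality only for $3i=m$, the theorem follows from the first computation. ∎

## 5. Cycles on the Jacobian

### 5.1. Statement of the theorem

Let $C$ be a curve and $o\in C$ a point. For a nonempty finite set $S$, the modified diagonal of Gross and Schoen [GS] is
$$\Gamma_S=\sum_{\emptyset\ne S'\subset S}(-1)^{|S\smallsetminus S'|}\ \Delta_{S'}\times o^{\,S\smallsetminus S'}\ \in A^{|S|-1}(C^S),$$
where $\Delta_{S'}$ is the small diagonal. For a partition $P$ of $[m]$, let $\Gamma_P\in A^{m-|P|}(C^m)$ be the exterior product of the $\Gamma_S$ with $S\in P$.

Let $\ell$ be the first Chern class of the normalized Poincaré bundle on $C\times\operatorname{Jac}(C)$, and put
$$p_i=\mathrm{pr}_*\bigl(\ell^{\,i+1}\bigr)/(i+1)!\ \in A^i(\operatorname{Jac}(C)).$$
Up to sign, $p_i$ is the Fourier transform of $C_{(i-1)}$; see [Bea]. In particular $p_i=0$ if and only if $C_{(i-1)}=0$.

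**Theorem 5.1.1.** *Let $d\ge1$, and let $C$ be a very general fibre of a family with at least $2g+2d-4$ moduli.*

(i) *For every $m$, the classes $\Gamma_P$ with $|P|=m-d$ are linearly independent in $A^d(C^m)$.*

(ii) *The monomials $p_{i_1}\cdots p_{i_k}$ with $i_1+\dots+i_k=d$ are linearly independent in $A^d(\operatorname{Jac}(C))$.*

**Corollary 5.1.2.** *Let $1\le s<g/2$. The largest number of moduli of a family whose fibres all satisfy $C_{(s)}=0$ is $2g+2s-3$. If $s\geq g/2$, then $C_{(s)}=0$ for every curve.*

*Proof.* Theorem 5.1.1(ii), with $d=s+1$, gives the upper bound. By [CvG], we have $C_{(s)}=0$ on the $(s+1)$-gonal locus. This locus has dimension $2g+2s-3$ if $s<g/2$, and it is the whole of $\mathcal M_g$ otherwise. ∎

For example, on a very general $k$-gonal curve we have $C_{(s)}\neq0$ exactly for $s\le k-2$. For $k\le g/2+1$, the same holds at a very general point of any divisor in the $k$-gonal locus.

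### 5.2. Proof of Theorem 5.1.1

The hypothesis says that $r=2d-1$ satisfies $r\le g-c$. By Theorem 3.1.1 we may assume that the family satisfies $(D_r)$. By Remark 2.2.3 we are free to replace $B$ by any connected variety étale over it. In particular we may assume that $o$ is a section.

*Part* (i). Put $k=m-d$. Suppose that a rational combination $z=\sum_{|P|=k}a_P\Gamma_P$ is algebraically trivial on the very general fibre. We must show that all the $a_P$ vanish.

Spreading out the equivalence, we obtain after an étale base change:

- a smooth projective morphism $f:\mathcal D\to B$ whose fibres are connected curves, with disjoint sections $\sigma_0,\sigma_1,\sigma_\infty$;
- a cycle $Z$ on $\mathcal D\times_B\mathcal C^m$ such that $\sigma_1^*[Z]-\sigma_0^*[Z]=[z]$ in $H^{2d}(\mathcal C^m)$.

Let $\mathbb E$ be the local system with fibres $H^1(D\smallsetminus\sigma_\infty,\{\sigma_0,\sigma_1\})$, where $D$ is a fibre of $f$. It is an extension
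$$0\to\mathbb C\to\mathbb E\to R^1f_*\mathbb C\to0 .$$
The pair $(D\smallsetminus\sigma_\infty,\{\sigma_0,\sigma_1\})$ has cohomology only in degree one. Taking the fibre product with $\mathcal C^m$, we get an exact sequence
$$H^{2d}\bigl((\mathcal D\smallsetminus\sigma_\infty)\times_B\mathcal C^m\bigr)\to H^{2d}(\mathcal C^m)^{\oplus2}\to H^{2d}(\mathcal C^m,\mathbb E).$$
The second map takes the difference of the two components and applies $\mathbb C\to\mathbb E$. Hence $[z]$ maps to zero in $H^{2d}(\mathcal C^m,\mathbb E)$.

By Proposition 3.4.1, the local system $\mathbb E$ satisfies the hypothesis of Lemma 4.2.1 with $w=1$. Consider the complex $\mathsf T$ of Lemma 4.2.2, with coefficients in $\mathbb E$, for $t=0$ and the set $[m]$. It computes $H^*(\mathcal C^m,\mathbb E)$.

Let $x_{\mathcal X}\mathsf Q(J)$ be a summand of a graded piece with $|\mathcal X|=k'<k$. Its cohomology in degree $2d-1$ is the cohomology of $\mathsf Q(J)$ in degree
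$$2d-1-2(m-|J|-k')=2|J|-2(k-k')-1 .$$
This number is at most $2|J|-3$ and at most $r$, so the cohomology vanishes. It follows that $H^{2d-1}(\mathsf T/\mathsf T^k)=0$, and therefore the map
$$H^{2d}(\mathsf T^k/\mathsf T^{k+1})\to H^{2d}(\mathsf T/\mathsf T^{k+1}) \tag{5.1}$$
is injective.

By the definition of the $\Gamma_P$, we can write $z=\sum_{\mathcal X}\delta_{\mathcal X}\alpha_{\mathcal X}$, where $\mathcal X$ runs over the packings of $[m]$ with $k$ blocks. Each $\alpha_{\mathcal X}$ is a multiple of the section $o^{J}$ of $\mathcal C^J$, with $J=[m]\smallsetminus\mathcal X$. If $\mathcal X$ is a partition $P$ of $[m]$, then $\alpha_{\mathcal X}$ is the constant $a_P$.

By Lemma 4.2.2, $z$ is cohomologous in $\mathsf T$ to $\sum x_{\mathcal X}\alpha_{\mathcal X}$, which lies in $\mathsf T^k$. Since $[z]=0$ and (5.1) is injective, this sum has class zero in
$$H^{2d}(\mathsf T^k/\mathsf T^{k+1})=\bigoplus_{\mathcal X}x_{\mathcal X}\,H^{2|[m]\smallsetminus\mathcal X|}\,\mathsf Q([m]\smallsetminus\mathcal X).$$
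Its component at $\mathcal X=P$ is the image of $a_P$ in $H^0(B,\mathbb E)$. As $\mathbb C\to\mathbb E$ is injective, $a_P=0$.

*Part* (ii). Suppose there is a nontrivial linear relation among the monomials. Let $k$ be the largest number of factors of a monomial occurring in it, and put $m=d+k$. Let $u:C^m\to\operatorname{Jac}(C)$ be the map $(x_j)\mapsto\sum(x_j-o)$.

On $C\times C^m$, with the first factor indexed by $0$, the class $\ell$ pulls back to $\sum_j\gamma_j$. Here $\gamma_j=\Delta_{0j}-o_0-o_j$, and $o_j$ is the pull-back of $o$ from the $j$-th factor. Thus
$$u^*p_i=\mathrm{pr}_*\bigl((\gamma_1+\dots+\gamma_m)^{i+1}\bigr)/(i+1)!\, .$$

Let $e_j:C^m\to C^m$ replace the $j$-th coordinate by $o$, and put $\Pi=\prod_j(1-e_j^*)$. The operator $e_j^*$ kills $\gamma_j$ and fixes the other $\gamma_{j'}$. So when we expand $u^*(p_{i_1}\cdots p_{i_{k'}})$, the operator $\Pi$ keeps exactly the terms in which every index $j$ occurs. Each term contains $d+k'$ factors $\gamma_j$. If $k'<k$ no term survives, and if $k'=k$ the surviving terms contain each index once.

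For $|S|\ge2$ we have $\mathrm{pr}_*\prod_{j\in S}\gamma_j=\Gamma_S$, because $o_0^2=0$ and $o_0\cdot(\Delta_{0j}-o_j)=0$. Hence
$$\Pi\,u^*(p_{i_1}\cdots p_{i_k})=\sum_{(S_1,\dots,S_k)}\Gamma_{\{S_1,\dots,S_k\}},$$
where the sum runs over the ordered partitions of $[m]$ with $|S_a|=i_a+1$.

Distinct monomials involve disjoint nonempty sets of partitions. Our relation therefore yields a nontrivial relation among the $\Gamma_P$, contradicting part (i). ∎

### 5.3. Conclusions

The proof of Theorem 5.1.1 used only condition $(D_{2d-1})$. For $2\le d\le g/2+1$, the $d$-gonal locus has codimension $c=g-2d+2$, and on it $p_d=0$. So $(D_{g-c+1})$ fails for every family dominating this locus, and the bound $r\le g-c$ in Theorem 3.1.1 is optimal.

We have not treated the case where $c>0$ and $r=g-c$ is even. Nor does our method classify the extremal families in Corollary 5.1.2, which leaves the following question open in general.

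**Problem 3.** *Let $1\le s<g/2$. Is the $(s+1)$-gonal locus the only subvariety of $\mathcal M_g$ of dimension $2g+2s-3$ on which $C_{(s)}=0$?*
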